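\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\I}{\mathrm{I}}
\newcommand{\II}{\mathrm{I\!I}}
\newcommand{\III}{\mathrm{I\!I\!I}}
\newcommand{\CC}{\mathcal{CC}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\Vol}{\operatorname{Vol}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\begin{document}
\title[Second conformal structure and curvature of convex boundaries]{Prescribing the second conformal structure and the curvature on the boundary of a convex hyperbolic 3-manifold}
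\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study hyperbolic metrics on a compact 3-manifold for which the boundary is smooth, strictly convex, and negatively curved. We prove that the conformal class of the second fundamental form and the Gauss curvature are free and complete boundary data: every conformal structure on the boundary, paired with every smooth function taking values in $(-1,0)$, comes from exactly one such metric up to isotopy. The boundary is allowed to be compressible. The main step is an inequality which says that, in any deformation preserving the curvature function, the traceless variations of the first and third fundamental forms have positive inner product. The inequality also gives infinitesimal rigidity for boundary conditions whose type changes within a boundary component.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a compact, connected, oriented 3-manifold whose interior admits a convex cocompact hyperbolic metric. We assume throughout that $S = \partial M$ is nonempty and that its components have genus at least two. A smooth hyperbolic metric on $M$ is \emph{convex} if the second fundamental form $\II$ of $S$ is positive definite. In that case $S$ carries three Riemannian metrics, namely its fundamental forms $\I$, $\II$, and $\III$. The conformal class $[\II]$ is known as the \emph{second conformal structure} of $S$.

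The Weyl problem for $M$ asks which boundary data can be prescribed, and whether they determine the metric. Labourie \cite{Labourie92a} proved that every metric on $S$ with curvature greater than $-1$ occurs as $\I$. Schlenker \cite{Schlenker06} proved that it occurs only once, and he solved the same problem for $\III$. Chen and Schlenker \cite{ChSc22} allowed different types of data on different components, and a version for hyperbolic ends appears in \cite{Schlenker26}. The two limiting positions of the boundary are also understood. At infinity the appropriate datum is a conformal structure, by the theorem of Ahlfors and Bers \cite{Bers60,Kra72,Marden74}. On the convex core, Dular and Schlenker recently proved that either the bending lamination (when it is nonzero) \cite{DuSc24} or the induced metric \cite{DuSc26} determines the manifold.

Much less is known about $\II$. For ovaloids in $\R^3$, Grove \cite{Grove57} showed that $\II$ and the Gauss curvature together determine the surface. In hyperbolic 3-manifolds the second conformal structure has been studied on surfaces of constant curvature. Labourie \cite{Labourie92b} used it, along with a holomorphic quadratic differential, to parametrize hyperbolic ends. Mazzoli \cite{Mazzoli19} showed that these parameters converge to the conformal structure and the Schwarzian at infinity, and that the ends which come from $M$ form a Lagrangian submanifold of the cotangent bundle of Teichm\"uller space. These results suggest that $[\II]$ should be the datum for a theorem of Ahlfors--Bers type at finite distance. We prove such a theorem with an arbitrary negative curvature function. Once the curvature varies, there is no holomorphic quadratic differential and the problem is infinite dimensional, since it matters how the curvature function is positioned with respect to the conformal structure.

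Section \ref{sec:Mono} contains the main estimate. Theorem \ref{thm:mono} states that a nontrivial first order deformation which preserves the curvature function changes $\I$ and $\III$ in positively correlated directions. Schlenker's rigidity theorems show that the relevant quadratic form is nondegenerate, and the Schl\"afli formula shows that it is symmetric. We find its sign by moving the boundary to infinity through parallel surfaces.

In Section \ref{sec:Compact} we show that bounds on $[\II]$ and on the curvature control the hyperbolic structure and all derivatives of the boundary. The two results are combined in Section \ref{sec:Main} to prove Theorem \ref{thm:main}: for every conformal structure $c$ on $S$ and every smooth $K : S \rightarrow (-1,0)$, there is a unique convex hyperbolic metric with $[\II] = c$ and boundary curvature $K$. Section \ref{sec:App} gives applications to mixed boundary conditions and to Fuchsian manifolds.

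\section{Preliminaries} \label{sec:Prelim}

Metrics, conformal structures, and functions are smooth unless another regularity is specified. We write $\T$ for the Teichm\"uller space of $S$, which is the product of the Teichm\"uller spaces of its components, and $n$ for the real dimension of $\T$.

\subsection{Convex boundaries}

Let $g$ be a convex hyperbolic metric on $M$. Let $\nu$ be the outward unit normal of $S$ and let $B = \nabla \nu$ be the shape operator, so that $\II = \I(B\cdot,\cdot)$ and $\III = \I(B\cdot,B\cdot)$. We set
$$H = \tr B \quad \text{and} \quad \kappa = \sqrt{\det B}.$$
By the Gauss equation, $\I$ has curvature $K = \kappa^2 - 1$ and $\III$ has curvature $K/(K+1)$. The area forms satisfy $da_\II = \kappa \, da_\I$. The Cayley--Hamilton theorem gives
\begin{equation} \label{CH}
H \, \II = \kappa^2 \, \I + \III.
\end{equation}
If $T$ is a symmetric 2-tensor on $S$, then $T_0 = T - \tfrac12 (\tr_\II T) \II$ denotes its traceless part \emph{with respect to $\II$}. Two convex hyperbolic metrics are \emph{equivalent} if they differ by a diffeomorphism of $M$ which fixes $S$ pointwise and is isotopic to the identity.

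The manifold $(M,g)$ extends uniquely to a complete convex cocompact manifold $N$. The preimage of $M$ in $\HH^3$ is convex, $M$ contains the convex core of $N$, and the normal exponential map is a diffeomorphism from $S \times (0,\infty)$ onto $N \setminus M$ (see e.g., \cite{CEG87}). The parallel surface at distance $r$ has first and third fundamental forms
\begin{equation} \label{parallel}
\begin{gathered}
\I\big((\cosh r + B \sinh r)\cdot, (\cosh r + B \sinh r)\cdot\big), \\
\I\big((\sinh r + B \cosh r)\cdot, (\sinh r + B \cosh r)\cdot\big).
\end{gathered}
\end{equation}
Following the normal rays identifies $S$ with the conformal boundary of $N$, and the conformal structure at infinity becomes the class of $\I + 2 \II + \III$. It also gives a marking of $N$, that is, an isotopy class of diffeomorphisms from $M$ to the union of $N$ with its conformal boundary.

\begin{lemma} \label{lem:qc}
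If $K < 0$, then the identity map from $(S,[\II])$ to $(S,[\I + 2\II + \III])$ is quasiconformal with dilatation at most $1/\min \kappa$.
\end{lemma}

\begin{proof}
Let $k_1, k_2$ be the principal curvatures at a point. The map stretches the principal directions by the factors $(1+k_i)/\sqrt{k_i}$. The quotient of these factors is
$$\frac{\sqrt{k_2} + \kappa \sqrt{k_1}}{\sqrt{k_1} + \kappa \sqrt{k_2}},$$
which lies between $\kappa$ and $1/\kappa$ because $\kappa < 1$.
\end{proof}

\subsection{Deformation spaces}

Let $\CC$ be the space of convex cocompact hyperbolic manifolds marked by $M$, with the smooth structure defined by the holonomy. We will use the following two results. The first is the theorem of Ahlfors and Bers in its general form \cite{Bers60,Kra72,Marden74}, and the second is due to Labourie \cite{Labourie91}.

\begin{proposition} \label{prop:AB}
The map $\CC \rightarrow \T$ which assigns to a manifold its conformal structure at infinity is a diffeomorphism.
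\end{proposition}

\begin{proposition} \label{prop:Labourie}
For each $k \in (-1,0)$, every $N \in \CC$ contains exactly one compact convex neighborhood of its convex core whose boundary is smooth and has constant curvature $k$.
\end{proposition}

Fix $N \in \CC$ and a compact neighborhood $M^+$ of its convex core with smooth, strictly convex boundary. By the Ehresmann--Thurston principle \cite{CEG87}, the metric of $M^+$ is the member $g_0$ of a smooth family of convex hyperbolic metrics $g_y$ on $M^+$, defined for $y$ near $0$ in $\R^n$, such that $y$ is a coordinate system on $\CC$. We call such a family a \emph{chart}. If a convex metric $g$ on $M$ extends to the manifold with coordinate $y$, and $M$ lies in the interior of $M^+$, then the equivalence class of $g$ is determined by $y$ and the boundary map $f : S \rightarrow M^+$. We say that a sequence of classes \emph{converges} if, in some chart, the coordinates $y$ converge and the boundary maps converge in $C^\infty$ to those of a convex metric.

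Now let $g$ be a convex metric on $M$, and choose a chart centered at its extension with $M$ in the interior of $M^+$. A \emph{first order deformation} of $g$ is a triple
$$x = (\dot y, \varphi, v) \in \R^n \oplus C^\infty(S) \oplus C^\infty(TS).$$
It changes the ambient metric with velocity $\dot y$ and the boundary map with velocity $\varphi \nu + v$. We write $\delta$ or $\delta_x$ for the resulting variation of the boundary data, and $\partial_{\dot y}$ for the variation under $(\dot y, 0, 0)$.

Under $(0,\varphi,0)$, the position $f$ and the normal $\nu$, viewed in the hyperboloid model, vary by $\varphi \nu$ and $\varphi f - df(\nabla \varphi)$. Consequently $\delta B = \varphi (1 - B^2) - \Hess \varphi$, where the gradient and the Hessian endomorphism are taken with respect to $\I$. For a general $x$ we obtain
\begin{equation} \label{variations}
\begin{aligned}
\delta \I &= \partial_{\dot y} \I + 2 \varphi \, \II + \Lie_v \I, \\
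\delta \III &= \partial_{\dot y} \III + 2 \varphi \, \II + \Lie_{v - B^{-1} \nabla \varphi} \III, \\
\delta K &= \partial_{\dot y} K + L \varphi + dK(v),
\end{aligned}
\end{equation}
where $\Lie$ is the Lie derivative and
\begin{equation} \label{Jacobi}
L \varphi = - \kappa^2 \tr (B^{-1} \Hess \varphi) - K H \varphi.
\end{equation}
Suppose that $K < 0$. Then $L$ is elliptic and its zeroth order coefficient is positive. By the maximum principle $L$ is injective, even after a first order term is added. It has index zero, so it is invertible between the usual Sobolev or H\"older spaces.

\subsection{Rigidity and the Schl\"afli formula}

The next result is due to Schlenker. It consists of the two infinitesimal rigidity lemmas stated in the introduction of \cite{Schlenker06}.

\begin{proposition} \label{prop:rigid}
Let $x$ be a first order deformation of a convex hyperbolic metric on $M$. If $\delta_x \I = 0$ or $\delta_x \III = 0$, then $x = 0$.
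\end{proposition}

The conclusion in \cite{Schlenker06} is that the deformation is trivial modulo isotopy, which means that $\dot y = 0$ and $\varphi = 0$. Then $v$ is a Killing field for $\I$ or $\III$, and it vanishes because the components of $S$ have genus at least two.

The Schl\"afli formula of Rivin and Schlenker \cite{RiSc99} states that, along any smooth family of hyperbolic metrics on $M$,
$$2 \, \delta \Vol(M) = \int_S \big( \delta H + \tfrac12 \langle \delta \I, \II \rangle_\I \big) \, da_\I.$$
We subtract this from the variation of $\int_S H \, da_\I$ and use $H - B = \kappa^2 B^{-1}$. For convex metrics the result is
\begin{equation} \label{Schlafli}
\delta \Big( \int_S H \, da_\I - 2 \Vol(M) \Big) = \frac12 \int_S \langle \delta \I, H \I - \II \rangle_\I \, da_\I = \frac12 \int_S \kappa \, \tr_\II (\delta \I) \, da_\II.
\end{equation}

\section{Deformations that preserve the curvature} \label{sec:Mono}

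For two first order deformations $x, x'$ of a convex metric, define
$$Q(x,x') = \int_S \frac{\kappa}{H} \, \big\langle (\delta_x \I)_0, (\delta_{x'} \III)_0 \big\rangle_\II \, da_\II.$$

\begin{theorem} \label{thm:mono}
Let $g$ be a convex hyperbolic metric on $M$ with $K < 0$. If $x \ne 0$ is a first order deformation of $g$ with $\delta_x K = 0$, then $Q(x,x) > 0$.
\end{theorem}

If $\delta K = 0$, then $\delta \kappa = 0$, so differentiating \eqref{CH} and taking traceless parts gives
\begin{equation} \label{traceless}
H \, (\delta \II)_0 = \kappa^2 (\delta \I)_0 + (\delta \III)_0.
\end{equation}
The proof of the theorem rests on two lemmas. The first is a reciprocity law. Such laws were derived from Schl\"afli formulas by Krasnov and Schlenker \cite{KrSc09} and, for surfaces of constant curvature, by Mazzoli \cite{Mazzoli19}.

\begin{lemma} \label{lem:symmetric}
If $\delta_x K = \delta_{x'} K = 0$, then $Q(x,x') = Q(x',x)$.
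\end{lemma}

\begin{proof}
Let $P = \kappa \, \II^{-1} da_\II$, so that the last integrand in \eqref{Schlafli} is the contraction $P \cdot \delta \I$. Choose a two parameter family of convex metrics with velocities $x$ and $x'$. By \eqref{Schlafli} and the equality of mixed partial derivatives,
$$\int_S \delta_{x'} P \cdot \delta_x \I = \int_S \delta_x P \cdot \delta_{x'} \I.$$
When $\delta \kappa = 0$, we have $\delta P \cdot T = - \kappa \langle (\delta \II)_0, T_0 \rangle_\II \, da_\II$ for every symmetric tensor $T$. Hence the left side of
$$\int_S \kappa \big\langle (\delta_x \I)_0, (\delta_{x'} \II)_0 \big\rangle_\II \, da_\II = \int_S \frac{\kappa^3}{H} \big\langle (\delta_x \I)_0, (\delta_{x'} \I)_0 \big\rangle_\II \, da_\II + Q(x,x')$$
is symmetric in $x$ and $x'$. The equality here is \eqref{traceless}. The first term on the right is symmetric as well, and the lemma follows.
\end{proof}

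\begin{lemma} \label{lem:injective}
Suppose that $K < 0$ and $\delta_x K = 0$. If $(\delta_x \I)_0 = 0$ or $(\delta_x \III)_0 = 0$, then $x = 0$.
\end{lemma}

\begin{proof}
In the first case, $\delta_x \I = 2 u \, \II$ for some function $u$. By \eqref{variations}, the deformation $(0,u,0)$ has the same effect on $\I$, so $x = (0,u,0)$ by Proposition \ref{prop:rigid}. Then $Lu = \delta_x K = 0$, which forces $u = 0$.

In the second case, $\delta_x \III = 2u \, \II$. The deformation $(0,u,B^{-1} \nabla u)$ has the same effect on $\III$, so it equals $x$. Therefore $Lu + dK(B^{-1} \nabla u) = 0$, and the maximum principle gives $u = 0$ again.
\end{proof}

We will determine the sign of $Q$ by deforming it through nondegenerate forms. This device goes back to Hilbert's proof of Minkowski's inequality for mixed volumes \cite{Hilbert12}. The rescaling of parallel surfaces used below is the standard one from the theory of renormalized volume \cite{KrSc08}.

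\begin{proof}[Proof of Theorem \ref{thm:mono}]
For $0 \le \epsilon \le 1$, let
$$E_\epsilon = \tfrac12 \big( (1+B) + \epsilon (1-B) \big) \quad \text{and} \quad F_\epsilon = \tfrac12 \big( (1+B) - \epsilon (1-B) \big).$$
Both operators are positive definite. Define
$$\I_\epsilon = \I(E_\epsilon \cdot, E_\epsilon \cdot), \quad \II_\epsilon = \I(E_\epsilon \cdot, F_\epsilon \cdot), \quad \III_\epsilon = \I(F_\epsilon \cdot, F_\epsilon \cdot), \quad B_\epsilon = E_\epsilon^{-1} F_\epsilon,$$
and let $H_\epsilon = \tr B_\epsilon$, $\kappa_\epsilon = \sqrt{\det B_\epsilon}$, and $K_\epsilon = K / \det E_\epsilon$. At $\epsilon = 1$ these are the boundary data of $g$. At $\epsilon = 0$ we have $B_\epsilon = 1$, and all three forms equal $\tfrac14 (\I + 2\II + \III)$.

Suppose that $\epsilon = e^{-2r}$, and let $M_r$ be the closed $r$-neighborhood of $M$ in its extension. By \eqref{parallel}, the fundamental forms of $\partial M_r$ are $\epsilon^{-1} \I_\epsilon$, $\epsilon^{-1} \II_\epsilon$, and $\epsilon^{-1} \III_\epsilon$, and its shape operator is $B_\epsilon$. Since $\det F_\epsilon - \det E_\epsilon = \epsilon K$, its curvature is $\epsilon K_\epsilon < 0$. Thus both lemmas apply to $M_r$.

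Perform the same construction for each metric $g_y|_M$ in the chart, identifying the ends by their normal exponential maps. This gives a chart for the deformations of $M_r$. In terms of the rescaled data, the formulas \eqref{variations} for $M_r$ read
\begin{equation} \label{rescaled}
\begin{aligned}
\delta \I_\epsilon &= \partial_{\dot y} \I_\epsilon + 2 \varphi \, \II_\epsilon + \Lie_v \I_\epsilon, \\
\delta \III_\epsilon &= \partial_{\dot y} \III_\epsilon + 2 \varphi \, \II_\epsilon + \Lie_{v - \epsilon B_\epsilon^{-1} \nabla \varphi} \III_\epsilon, \\
\delta K_\epsilon &= \partial_{\dot y} K_\epsilon + L_\epsilon \varphi + dK_\epsilon(v).
\end{aligned}
\end{equation}
Here $L_\epsilon \varphi = -\kappa_\epsilon^2 \tr(B_\epsilon^{-1} \Hess \varphi) - K_\epsilon H_\epsilon \varphi$, and derivatives are taken with respect to $\I_\epsilon$. All of the coefficients are smooth on $S \times [0,1]$, so we can use \eqref{rescaled} as a definition at $\epsilon = 0$. The operator $L_\epsilon$ is invertible for every $\epsilon \in [0,1]$ because $K_\epsilon < 0$.

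Let $\X$ be the Hilbert space $\R^n \oplus W^{1,2}(TS)$. For $(\dot y, v) \in \X$, the equation $\delta K_\epsilon = 0$ has the unique solution
\begin{equation} \label{phi}
\varphi = - L_\epsilon^{-1} \big( \partial_{\dot y} K_\epsilon + dK_\epsilon(v) \big) \in W^{3,2}(S).
\end{equation}
With this choice of $\varphi$, set
$$A_\epsilon(\dot y, v) = (\delta \I_\epsilon)_0 \quad \text{and} \quad D_\epsilon(\dot y, v) = (\delta \III_\epsilon)_0,$$
where the traceless parts refer to $\II_\epsilon$. These are bounded operators from $\X$ to the space of square integrable $\II_\epsilon$-traceless symmetric tensors. We give that space the inner product $\int_S (\kappa_\epsilon / H_\epsilon) \langle \cdot, \cdot \rangle_{\II_\epsilon} \, da_{\II_\epsilon}$.

We claim that $A_\epsilon$ and $D_\epsilon$ are isomorphisms. For any Riemannian metric $m$ on $S$, the operator $v \mapsto (\Lie_v m)_0$ is elliptic. Indeed, in a $\II_\epsilon$-orthonormal frame its symbol at a covector $\xi$ is a constant multiple of the product of $\xi$ and $m(v,\cdot)$, regarded as complex numbers. Its index does not depend on $m$, because metrics form a convex set. For $m = \II_\epsilon$ it is the conformal Killing operator, which has index $-n$. The terms involving $\dot y$ have finite rank, and by \eqref{phi} the terms involving $\varphi$ map $\X$ boundedly into $W^{1,2}$ and hence compactly into $L^2$. So $A_\epsilon$ and $D_\epsilon$ are Fredholm operators of index zero on $\X$.

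An element of either kernel is smooth. To see this, suppose that $v \in W^{j,2}$. Then $\varphi \in W^{j+2,2}$ by \eqref{phi}, and the elliptic equation for $v$ gives $v \in W^{j+1,2}$. For $\epsilon > 0$, the kernels therefore vanish by Lemma \ref{lem:injective} applied to $M_r$. For $\epsilon = 0$, the identity $\I_\epsilon = \III_\epsilon$ holds for every $y$, so \eqref{rescaled} shows that $A_0 = D_0$. If $A_0(\dot y, v) = 0$, then $\dot y$ changes the conformal structure at infinity only by an infinitesimal diffeomorphism. Hence $\dot y = 0$ by Proposition \ref{prop:AB}. It follows that $v$ is a conformal vector field, so $v = 0$. This proves the claim.

Now $T_\epsilon = A_\epsilon^* D_\epsilon$ is an invertible operator on $\X$ which depends continuously on $\epsilon \in [0,1]$ in the operator norm. For $\epsilon > 0$ it is self-adjoint, by Lemma \ref{lem:symmetric} applied to $M_r$ and the density of smooth vector fields. The operator $T_0 = A_0^* A_0$ is self-adjoint and positive. The minimum of the spectrum of $T_\epsilon$ is thus a continuous function of $\epsilon$ which is positive at $0$ and never vanishes. Therefore $T_1$ is positive definite. Its quadratic form is $Q$, restricted to the deformations with $\delta K = 0$.
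\end{proof}

\begin{corollary} \label{cor:rigid}
Let $g$ be a convex hyperbolic metric on $M$ with $K < 0$. If $\delta_x K = 0$ and $(\delta_x \II)_0 = 0$, then $x = 0$.
\end{corollary}

\begin{proof}
Equation \eqref{traceless} gives $(\delta_x \III)_0 = -\kappa^2 (\delta_x \I)_0$, so $Q(x,x) \le 0$.
\end{proof}

\section{Compactness} \label{sec:Compact}

\begin{theorem} \label{thm:compact}
Let $g_i$ be convex hyperbolic metrics on $M$ with second conformal structures $c_i$ and boundary curvatures $K_i$. Suppose that $c_i \rightarrow c$ and $K_i \rightarrow K$ in $C^\infty$, where $c$ is a conformal structure and $-1 < K < 0$. Then a subsequence of the classes of $g_i$ converges to the class of a convex metric with second conformal structure $c$ and boundary curvature $K$.
\end{theorem}

We first bound the position of the boundary.

\begin{lemma} \label{lem:distance}
If $K < 0$, then every point of $M$ is within distance $\tanh^{-1} (\max \kappa)$ of the convex core.
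\end{lemma}

\begin{proof}
The distance to the core attains its maximum $d > 0$ on $M$ at a point $p \in S$. Lift to $\HH^3$, and let $q$ be the point of the lifted core nearest to $p$. The plane through $q$ orthogonal to the segment $pq$ bounds a half-space containing the lifted core. The lift of $M$ lies in the $d$-neighborhood of this half-space and touches its boundary at $p$. That boundary has both principal curvatures equal to $\tanh d$, so $\kappa(p) \ge \tanh d$.
\end{proof}

In coordinates which are conformal for $\II$, a convex surface satisfies an elliptic system that goes back to Darboux. Lewy and Heinz used systems of this kind to obtain estimates for the Weyl problem \cite{Heinz59}, and we follow their approach. Let $*$ be the Hodge star of $[\II]$ on 1-forms. The Codazzi equation says that $\kappa^2 B^{-1}$ is divergence free for $\I$. Since $\kappa^2 \, \II^{-1} da_\I = \kappa \, \II^{-1} da_\II$, every function $u$ on $S$ satisfies
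\begin{equation} \label{divergence}
d(\kappa * du) = \kappa^2 \tr (B^{-1} \Hess u) \, da_\I.
\end{equation}
The same identity holds for maps, with $\Hess u$ replaced by the second fundamental form of the map. Applying it to the identity map $\id : S \rightarrow (S,\I)$ and to the boundary map $f$ gives
\begin{equation} \label{Darboux}
d^\nabla (\kappa * d \id) = 0 \quad \text{and} \quad d^\nabla (\kappa * df) = -2 \kappa^2 \nu \, da_\I.
\end{equation}
Note that $\nu \, da_\I = (\partial_1 f \times \partial_2 f) \, dx_1 \wedge dx_2$ in oriented local coordinates.

\begin{lemma} \label{lem:gradient}
Suppose that $K < 0$, and let $h$ be a metric in the class $[\II]$. Then $\tr_h \III = \kappa^2 \tr_h \I$ and
$$\max_S \, \tr_h \I \le C \int_S H \, da_\I,$$
where $C$ stays bounded when $h$ and $\log \kappa$ range over $C^\infty$-compact sets.
\end{lemma}

\begin{proof}
We have $\tr_\II \III = H = \kappa^2 \tr_\II \I$, which gives the first assertion. Let $e = \tr_h \I$ and $J = da_\I / da_h$. By \eqref{Darboux}, the map $u = \id : (S,h) \rightarrow (S,\I)$ has tension field $\tau = -du(\nabla^h \log \kappa)$. If $K_h$ is the curvature of $h$, then the Bochner formula \cite{EeSa64} gives
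\begin{align*}
\tfrac12 \Delta_h e &= |\nabla du|^2 + \langle \nabla \tau, du \rangle + K_h e - 2 K J^2 \\
&\ge |\nabla du|^2 - C |\nabla du| \sqrt{e} - C e & (\text{since } K < 0) \\
&\ge -C' e.
\end{align*}
The mean value inequality for subsolutions \cite[Theorem 9.20]{GiTr} bounds $\max e$ by a multiple of
$$\int_S e \, da_h = \int_S \tr_\II \I \, da_\II = \int_S \frac{H}{\kappa} \, da_\I. \qedhere$$
\end{proof}

To prevent the Jacobian from vanishing in the limit we use Lewy's argument \cite{Lewy36}, together with the following theorem of Hartman and Wintner \cite{HaWi53}.

\begin{proposition} \label{prop:HW}
Let $u$ be a real $C^2$ function near $0$ in the complex plane such that $|\Delta u| \le C(|u| + |du|)$, $u(0) = 0$, and $du(0) = 0$. Then either $u$ vanishes near $0$, or $\partial u / \partial z = a z^m + o(|z|^m)$ for some $a \ne 0$ and some integer $m \ge 1$.
\end{proposition}

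\begin{proof}[Proof of Theorem \ref{thm:compact}]
We pass to subsequences without comment. The functions $\kappa_i$ eventually take values in a fixed compact subset of $(0,1)$. By Lemma \ref{lem:qc}, the conformal structures at infinity stay in a compact subset of $\T$. By Proposition \ref{prop:AB}, the extensions $N_i$ of $g_i$ converge to some $N \in \CC$. By Lemma \ref{lem:distance}, the copy $M_i$ of $M$ in $N_i$ lies within a fixed distance $R$ of the core.

Choose a smooth, strictly convex neighborhood $M^-$ of the core of $N$, let $M^+$ be its closed $(R+2)$-neighborhood, and choose a chart $g_y$ on $M^+$. Then $N_i$ has coordinate $y_i \rightarrow 0$. For large $i$, the set $M^-$ is convex for $g_{y_i}$, so it contains the core of $N_i$. Hence the interior of $(M^+,g_{y_i})$ contains $M_i$ together with its closed $1$-neighborhood. Let $f_i : S \rightarrow M^+$ be the boundary maps and let $\nu_i$ be their normals.

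\emph{Convergence of the boundary maps.} By \eqref{parallel}, the shell between $\partial M_i$ and the parallel surface at distance $1$ has volume at least $\tfrac12 \sinh^2 (1) \int_S H_i \, da_{\I_i}$. The shell lies in $M^+$, so these integrals are bounded. Choose metrics $h_i \in c_i$ which converge smoothly to $h \in c$. By Lemma \ref{lem:gradient}, both $f_i$ and $\nu_i$ are uniformly Lipschitz. In local coordinates, the second equation in \eqref{Darboux} is a uniformly elliptic system with scalar principal part and smoothly convergent coefficients, and its right side is quadratic in $df_i$. The $W^{2,p}$ and Schauder estimates therefore bound all derivatives of $f_i$. So $f_i \rightarrow f$ in $C^\infty$, and $\nu_i$ converges uniformly to a unit field $\nu$ orthogonal to the image of $df$.

\emph{The limit is an immersion.} The Jacobians $J_i = da_{\I_i} / da_{h_i}$ converge uniformly to the Jacobian $J \ge 0$ of $f$. By the Gauss--Bonnet theorem, each component of $(S,\I_i)$ has area at least $4\pi$. Thus $J$ does not vanish identically on any component, and it suffices to show that its zero set is open.

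Suppose that $J(p) = 0$. Near $p$, use convergent isometric coordinates to view $f_i$ and $f$ as maps into the hyperboloid $\HH^3 \subset \R^{3,1}$. Since $df_p$ has rank at most one, there is a unit vector $w \in T_{f(p)} \HH^3$ orthogonal to $\nu(p)$ and to the image of $df_p$. Let $u_i = \langle f_i, w \rangle$ and $u = \langle f, w \rangle$. Then $u(p) = 0$ and $du(p) = 0$. On a fixed small disk around $p$, for large $i$,
\begin{equation} \label{nonvanishing}
|du_i|_{\I_i}^2 = 1 + u_i^2 - \langle \nu_i, w \rangle^2 \ge \tfrac14.
\end{equation}
Comparing singular values shows that $J_i |du_i|_{\I_i} \le |df_i|_{h_i} |du_i|_{h_i}$, so $J_i \le C |du_i|_{h_i}$ on the disk. We have $\Hess u_i = u_i - \langle \nu_i, w \rangle B_i$, and so \eqref{divergence} becomes
$$d(\kappa_i * du_i) = \big( \kappa_i u_i \tr_{h_i} \I_i - 2 \kappa_i^2 \langle \nu_i, w \rangle J_i \big) \, da_{h_i}.$$
In the limit we find that $J \le C|du|$ and $|\Delta u| \le C (|u| + |du|)$ in a $c$-conformal coordinate centered at $p$. If $u$ did not vanish near $p$, then by Proposition \ref{prop:HW} the form $du$ would be nonzero on a small circle around $p$ and would have nonzero winding number there. The same would be true of $du_i$ for large $i$, which is impossible because $du_i$ has no zeros in the disk by \eqref{nonvanishing}. So $u$ vanishes near $p$, and therefore $J$ does too.

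It follows that $f$ is an immersion and that the fundamental forms of $f_i$ converge smoothly to those of $f$. Its shape operator is positive semidefinite with determinant $K + 1 > 0$. Hence $f$ is strictly convex, with curvature $K$ and second conformal structure $c$.

\emph{The limit is an embedding.} The normal exponential maps of $f_i$ are injective on $S \times (0,1)$. They converge smoothly to the normal exponential map of $f$, which is a local diffeomorphism by \eqref{parallel}. A local diffeomorphism which is a smooth limit of injective maps is injective. So it is enough to show that $f(p) = f(q)$ implies $\nu(p) = \nu(q)$.

The lifts of $M_i$ to $\HH^3$ converge locally to a closed convex set $\Omega$. Each lift of $f(p)$ lies in $\partial \Omega$, and the corresponding lift of $\nu(p)$ is the outward normal of a supporting plane. Since $f$ is a strictly convex immersion, $\Omega$ is not contained in a plane. Thus $\partial \Omega$ is a topological surface, and by invariance of domain it agrees near a lift of $f(p)$ with a smooth sheet of $f$. Hence $\Omega$ has only one outward normal there, as required.

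For large $i$, a small isotopy of $M^+$ now carries $f_i$ to $f$. It carries $M_i$ to a domain with strictly convex boundary $f(S)$, and the restriction of $g_0$ to this domain is the desired limit.
\end{proof}

\section{Existence and uniqueness} \label{sec:Main}

\begin{theorem} \label{thm:main}
Let $c$ be a conformal structure on $S$ and let $K : S \rightarrow (-1,0)$ be a smooth function. Then there is a convex hyperbolic metric on $M$ whose boundary has second conformal structure $c$ and Gauss curvature $K$. This metric is unique up to a diffeomorphism of $M$ which fixes $S$ pointwise and is isotopic to the identity.
\end{theorem}

An equivalence class of such metrics will be called a \emph{solution} for $(c,K)$. We count solutions by the continuity method. The first lemma provides the openness.

\begin{lemma} \label{lem:open}
Let $K_t : S \rightarrow (-1,0)$ be a smooth family of functions, and let $g$ be a solution for $(c,K_{t_0})$. Then $g$ has a neighborhood which contains exactly one solution for $(c,K_t)$ whenever $t$ is sufficiently close to $t_0$. This solution converges to $g$ as $t \rightarrow t_0$.
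\end{lemma}

\begin{proof}
Choose a chart $g_y$ for the deformations of $g$. For a small function $\varphi$, let $f_\varphi(p) = \exp_p (\varphi(p) \nu(p))$, using the metric $g_0$. Let $\II_{y,\varphi}$ and $K_{y,\varphi}$ be the second fundamental form and the curvature of $f_\varphi$ for the metric $g_y$. For a small vector field $v$ on $S$, let $\psi_v(p) = \exp_p(-v(p))$, using the metric $\I$. Every boundary map close to the inclusion can be written uniquely as $f_\varphi \circ \psi_v^{-1}$ with $\varphi$ and $v$ small. It gives a solution for $(c,K_t)$ if and only if
\begin{equation} \label{system}
[\II_{y,\varphi}] = \psi_v^* c \quad \text{and} \quad K_{y,\varphi} = K_t \circ \psi_v.
\end{equation}
Fix $0 < \alpha < 1$, and represent conformal structures by their Beltrami coefficients relative to $c$. Since $c$ and $K_t$ are smooth, the differences between the two sides in \eqref{system} define a smooth map of $t$ and
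$$(y,\varphi,v) \in \R^n \oplus C^{3,\alpha}(S) \oplus C^{2,\alpha}(TS)$$
with values in $C^{1,\alpha} \oplus C^{1,\alpha}$. Up to a bundle isomorphism, its derivative in $(y,\varphi,v)$ at the origin for $t = t_0$ is $x \mapsto ((\delta_x \II)_0, \delta_x K)$. This differs by a compact operator from
$$(\dot y, \varphi, v) \mapsto \big( (\Lie_v \II)_0 - (\nabla d \varphi)_0, \; L \varphi \big).$$
The last operator has index zero, because $L$ is invertible and the conformal Killing operator has index $-n$. Elements of the kernel of the derivative are smooth, by the same bootstrap as in the proof of Theorem \ref{thm:mono}, so they vanish by Corollary \ref{cor:rigid}. The implicit function theorem now gives a unique small solution of \eqref{system} for each $t$ near $t_0$.

It remains to check regularity. Suppose that $\varphi \in C^{j+1,\alpha}$ and $v \in C^{j,\alpha}$ with $j \ge 2$. The second equation in \eqref{system} is an elliptic Monge--Amp\`ere equation for $\varphi$ whose right side is in $C^{j,\alpha}$, so $\varphi \in C^{j+2,\alpha}$. The first equation then says that $\psi_v$ is conformal from a $C^{j,\alpha}$ structure to a smooth one, so $v \in C^{j+1,\alpha}$. By induction the solution is smooth. The accompanying Schauder estimates are uniform for $t$ near $t_0$, which gives convergence in $C^\infty$.
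\end{proof}

The continuity method starts from a constant function, where the problem is finite dimensional.

\begin{lemma} \label{lem:constant}
If $k \in (-1,0)$ is constant, then there is exactly one solution for $(c,k)$.
\end{lemma}

\begin{proof}
Let $\Phi : \CC \rightarrow \T$ assign to $N$ the isotopy class of the second conformal structure of the boundary given by Proposition \ref{prop:Labourie}. Since $L$ is invertible, this boundary depends smoothly on $N$, and so $\Phi$ is smooth. A tangent vector $\dot y$ determines a deformation $(\dot y, \varphi, 0)$ with $\delta K = 0$. If $d\Phi(\dot y) = 0$, then there is a vector field $v$ such that $x = (\dot y, \varphi, v)$ satisfies $(\delta_x \II)_0 = 0$. We still have $\delta_x K = 0$, because the curvature is constant. By Corollary \ref{cor:rigid}, $\dot y = 0$. So $\Phi$ is a local diffeomorphism.

By Lemma \ref{lem:qc}, $\Phi$ is at bounded Teichm\"uller distance from the diffeomorphism of Proposition \ref{prop:AB}, so it is proper. Thus $\Phi$ is a covering of the simply connected space $\T$ by the connected space $\CC$, and it is a bijection. In the one manifold where $\Phi$ takes the value determined by $c$, there is a boundary parametrization compatible with the marking for which $[\II] = c$. It is unique, since a conformal automorphism of $(S,c)$ which is isotopic to the identity is the identity.
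\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $K_t = tK - \tfrac12 (1-t)$ for $0 \le t \le 1$, and let $Z_t$ be the set of solutions for $(c,K_t)$. Each $Z_t$ is compact by Theorem \ref{thm:compact} and discrete by Lemma \ref{lem:open}, so it is finite. Fix $t_0$. For $t$ close to $t_0$, Lemma \ref{lem:open} gives exactly one element of $Z_t$ near each element of $Z_{t_0}$. There are no other elements when $t$ is close enough, since by Theorem \ref{thm:compact} any sequence of solutions with $t \rightarrow t_0$ has a subsequence converging to an element of $Z_{t_0}$. Hence the cardinality of $Z_t$ is locally constant on $[0,1]$. It equals one at $t = 0$ by Lemma \ref{lem:constant}, so it equals one at $t = 1$.
\end{proof}

\begin{remark}
The bound $K > -1$ is forced by strict convexity. Some upper restriction is also necessary, since $K$ must be negative somewhere on every component by the Gauss--Bonnet theorem. We make no claim about curvature functions which change sign. The assumption $K < 0$ is used both for the invertibility of \eqref{Jacobi} and for the estimates of Section \ref{sec:Compact}.
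\end{remark}

\section{Application to mixed and symmetric boundary data} \label{sec:App}

In the mixed problems of \cite{ChSc22}, one type of datum is chosen for each component of the boundary. Because $Q$ is the integral of a local expression, Theorem \ref{thm:mono} gives infinitesimal rigidity when the type changes within a component. No regularity is required of the interfaces.

\begin{proposition} \label{prop:mixed}
Let $g$ be a convex hyperbolic metric on $M$ with $K < 0$, and let $U_1, U_2, U_3$ be open sets whose union is dense in $S$. Suppose that a first order deformation $x$ preserves
\begin{enumerate}[(a)]
\item the first fundamental form on $U_1$,
\item the second conformal structure and the curvature on $U_2$, and
\item the third fundamental form on $U_3$.
\end{enumerate}
Then $x = 0$.
\end{proposition}

\begin{proof}
The curvatures of $\I$ and $\III$ are $K$ and $K/(K+1)$, so $\delta_x K$ vanishes on all three sets. By continuity it vanishes on $S$. The integrand of $Q(x,x)$ is zero on $U_1 \cup U_3$, and it is nonpositive on $U_2$ by \eqref{traceless}. By continuity it is nonpositive everywhere, so $x = 0$ by Theorem \ref{thm:mono}.
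\end{proof}

The uniqueness in Theorem \ref{thm:main} also turns symmetries of the data into isometries. In particular, it solves the corresponding problem for a single convex surface in a Fuchsian manifold.

\begin{proposition} \label{prop:Fuchsian}
Let $\Sigma$ be a closed, connected, oriented surface of genus at least two, with a conformal structure $c$ and a smooth function $K : \Sigma \rightarrow (-1,0)$. Let $M = \Sigma \times [-1,1]$ and prescribe $(c,K)$ on both boundary components. Then the extension of the solution is Fuchsian.
\end{proposition}

\begin{proof}
Let $g$ be the solution and let $\sigma(p,s) = (p,-s)$. The metric $\sigma^* g$ has the same boundary data as $g$. By Theorem \ref{thm:main}, $\sigma$ is isotopic to an isometry of $g$. This isometry reverses orientation and is homotopic to the identity, so it has a lift which extends to an orientation reversing isometry of $\HH^3$ commuting with the holonomy group. The lift fixes the attracting fixed point of every nontrivial element of the group, and hence it fixes the limit set pointwise. An orientation reversing M\"obius transformation with at least three fixed points is the reflection in a circle. So the limit set lies in a circle, and the group is Fuchsian.
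\end{proof}

\begin{thebibliography}{99}

\bibitem{Bers60}
L.~Bers.
Simultaneous uniformization.
\emph{Bull. Amer. Math. Soc.}, 66:94--97, 1960.

\bibitem{CEG87}
R.~D. Canary, D.~B.~A. Epstein, and P.~Green.
Notes on notes of Thurston.
In \emph{Analytical and geometric aspects of hyperbolic space}, London Math. Soc. Lecture Note Ser. 111, pages 3--92. Cambridge Univ. Press, 1987.

\bibitem{ChSc22}
Q.~Chen and J.-M. Schlenker.
The geometric data on the boundary of convex subsets of hyperbolic manifolds.
arXiv:2210.11782, 2022.

\bibitem{DuSc24}
B.~Dular and J.-M. Schlenker.
Convex co-compact hyperbolic manifolds are determined by their pleating lamination.
arXiv:2403.10090, 2024.

\bibitem{DuSc26}
B.~Dular and J.-M. Schlenker.
Convex co-compact hyperbolic manifolds are determined by the induced metric on the boundary of their convex core.
arXiv:2612.00396, 2026.

\bibitem{EeSa64}
J.~Eells and J.~H. Sampson.
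Harmonic mappings of Riemannian manifolds.
\emph{Amer. J. Math.}, 86:109--160, 1964.

\bibitem{GiTr}
D.~Gilbarg and N.~S. Trudinger.
\emph{Elliptic partial differential equations of second order}.
Springer, second edition, 1983.

\bibitem{Grove57}
V.~G. Grove.
On closed convex surfaces.
\emph{Proc. Amer. Math. Soc.}, 8:777--786, 1957.

\bibitem{HaWi53}
P.~Hartman and A.~Wintner.
On the local behavior of solutions of non-parabolic partial differential equations.
\emph{Amer. J. Math.}, 75:449--476, 1953.

\bibitem{Heinz59}
E.~Heinz.
On elliptic Monge--Amp\`ere equations and Weyl's embedding problem.
\emph{J. Analyse Math.}, 7:1--52, 1959.

\bibitem{Hilbert12}
D.~Hilbert.
\emph{Grundz\"uge einer allgemeinen Theorie der linearen Integralgleichungen}.
Teubner, 1912.

\bibitem{Kra72}
I.~Kra.
On spaces of Kleinian groups.
\emph{Comment. Math. Helv.}, 47:53--69, 1972.

\bibitem{KrSc08}
K.~Krasnov and J.-M. Schlenker.
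On the renormalized volume of hyperbolic 3-manifolds.
\emph{Comm. Math. Phys.}, 279:637--668, 2008.

\bibitem{KrSc09}
K.~Krasnov and J.-M. Schlenker.
A symplectic map between hyperbolic and complex Teichm\"uller theory.
\emph{Duke Math. J.}, 150:331--356, 2009.

\bibitem{Labourie91}
F.~Labourie.
Probl\`eme de Minkowski et surfaces \`a courbure constante dans les vari\'et\'es hyperboliques.
\emph{Bull. Soc. Math. France}, 119:307--325, 1991.

\bibitem{Labourie92a}
F.~Labourie.
M\'etriques prescrites sur le bord des vari\'et\'es hyperboliques de dimension 3.
\emph{J. Differential Geom.}, 35:609--626, 1992.

\bibitem{Labourie92b}
F.~Labourie.
Surfaces convexes dans l'espace hyperbolique et $\mathbb{CP}^1$-structures.
\emph{J. London Math. Soc. (2)}, 45:549--565, 1992.

\bibitem{Lewy36}
H.~Lewy.
On the non-vanishing of the Jacobian in certain one-to-one mappings.
\emph{Bull. Amer. Math. Soc.}, 42:689--692, 1936.

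\bibitem{Marden74}
A.~Marden.
The geometry of finitely generated Kleinian groups.
\emph{Ann. of Math. (2)}, 99:383--462, 1974.

\bibitem{Mazzoli19}
F.~Mazzoli.
Constant Gaussian curvature foliations and Schl\"afli formulas of hyperbolic 3-manifolds.
arXiv:1910.06203, 2019.

\bibitem{RiSc99}
I.~Rivin and J.-M. Schlenker.
The Schl\"afli formula in Einstein manifolds with boundary.
\emph{Electron. Res. Announc. Amer. Math. Soc.}, 5:18--23, 1999.

\bibitem{Schlenker06}
J.-M. Schlenker.
Hyperbolic manifolds with convex boundary.
\emph{Invent. Math.}, 163:109--169, 2006.

\bibitem{Schlenker26}
J.-M. Schlenker.
Equivariant isometric immersions of surfaces in hyperbolic space.
arXiv:2609.32300, 2026.

\end{thebibliography}

\end{document}
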